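\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fsu}{\mathfrak{su}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}

\title{Coarse embeddings between $p$-adic buildings,\\ with and without homomorphisms}
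\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a prime $p$ and take the Bruhat--Tits buildings of two semisimple $p$-adic groups. Fisher--Whyte (Geom.\ Topol.\ 2018) showed that homomorphisms between solvable subgroups, called $AN$-maps, give unexpected quasi-isometric embeddings of symmetric spaces and buildings. They left open the problem of determining exactly when an embedding exists. Is there an algebraic criterion that works in all ranks? Do $AN$-maps account for every embeddable pair of higher rank buildings?

For $p$-adic buildings, the answers are yes and no. A coarse embedding exists if and only if a quasi-isometric one does, and this happens if and only if there is a \emph{weak $AN$-map}. This is a graded linear injection that is only required to respect brackets between non-proportional roots. Neither building is assumed to be irreducible, and the ranks are arbitrary.

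The weaker notion is really needed. For a quadratic extension $E/\Q_p$, the building of $\mathrm{SL}_3(E)$ embeds quasi-isometrically in the building of $\mathrm{SU}_5(E/\Q_p)$. Both have rank two, and there is no $AN$-map between them. For extensions of large degree, the smallest symplectic target has asymptotically half the rank that an $AN$-map requires.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\fg$ be a semisimple Lie algebra over $\Q_p$, and let $\cB(\fg)$ be the Bruhat--Tits building of its adjoint group. Groups over a finite extension of $\Q_p$ are included, by restriction of scalars. A map $f$ between metric spaces is a \emph{coarse embedding} if
\[
\rho_-(d(x,y))\le d(f(x),f(y))\le \rho_+(d(x,y))
\]
for some nondecreasing functions $\rho_\pm$ that tend to infinity. It is a \emph{quasi-isometric embedding} if these functions can be taken affine. Lattices in semisimple $p$-adic groups are cocompact, so everything we say about buildings also applies to them.

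Margulis superrigidity says that homomorphisms of higher rank lattices have an algebraic origin. A basic goal of geometric group theory is to find out how much of this holds for embeddings that only respect large scale geometry. Fisher--Whyte~\cite{FW} began this study for symmetric spaces and buildings. When the ranks agree, they prove strong rigidity theorems. They also construct non-isometric embeddings from homomorphisms between the solvable groups $AN$ of the Iwasawa decompositions, and note that the construction works over $p$-adic fields too. A few equal rank cases are covered by neither result. When the rank increases, they describe it as a difficult question to determine precisely when an embedding exists. For coarse embeddings, Bensaid~\cite{Ben} proved that the rank cannot decrease, and asked whether adding a Euclidean factor to the target can make an embedding possible.

We answer both questions for $p$-adic buildings. The criterion turns out to be different from the existence of a homomorphism.

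We first fix some notation. Choose a maximal split torus of $\fg$, with restricted roots $\Phi$, positive roots $\Phi^+$ and simple roots $\Delta$. Put $\fn=\bigoplus_{\alpha\in\Phi^+}\fg_\alpha$. Anisotropic factors do not affect the building. The building of a rank one factor is a thick biregular tree, and all such trees are quasi-isometric. So we adopt the following convention for the domain: \emph{$\fg$ has no anisotropic factors, and each of its rank one factors is $\fsl_2(\Q_p)$.}

\begin{definition}\label{def:weak}
A \emph{weak $AN$-map} from $\fg$ to $\fh$ consists of a Lie algebra grading $\fh=\bigoplus_{\lambda\in\Q\Phi}\fh_\lambda$ and an injective linear map $\psi:\fn\to\fh$, with $\psi(\fg_\alpha)\subseteq\fh_\alpha$ for all $\alpha\in\Phi^+$, such that
\begin{equation}\label{eq:bracket}
[\psi X,\psi Y]=\psi[X,Y]\qquad(X\in\fg_\alpha,\ Y\in\fg_\beta)
\end{equation}
whenever $\alpha,\beta\in\Phi^+$ are not proportional. It is an \emph{$AN$-map} if \eqref{eq:bracket} holds for all $\alpha,\beta\in\Phi^+$.
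\end{definition}

Any continuous injective homomorphism from the group $AN$ to the target group yields an $AN$-map in this sense. One differentiates it on $N$, and grades $\fh$ by the valuations of the eigenvalues of $A$. The two notions in Definition~\ref{def:weak} can differ only if some root space has dimension greater than one. Here is our main result.

\begin{theorem}\label{thm:main}
For semisimple Lie algebras $\fg,\fh$ over $\Q_p$, with $\fg$ as in the convention above, the following are equivalent.
\begin{enumerate}
\item[(i)] $\cB(\fg)$ embeds quasi-isometrically in $\cB(\fh)$.
\item[(ii)] $\cB(\fg)$ embeds coarsely in $\cB(\fh)\times\R^k$ for some $k\ge0$.
\item[(iii)] There is a weak $AN$-map from $\fg$ to $\fh$.
\end{enumerate}
\end{theorem}

The word ``weak'' cannot be dropped, even for irreducible buildings of the same rank.

\begin{theorem}\label{thm:unitary}
Let $E/\Q_p$ be a quadratic extension, and let $\fsu_5$ be the Lie algebra of the quasi-split group $\mathrm{SU}_5(E/\Q_p)$. Then $\cB(\fsl_3(E))$ embeds quasi-isometrically in $\cB(\fsu_5)$, but there is no $AN$-map from $\fsl_3(E)$ to $\fsu_5$.
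\end{theorem}

\noindent{\bf Large extensions:} The buildings $\cB(\fsl_3(E))$ all have dimension two, so rank and dimension say nothing about how large a target they need. Theorem~\ref{thm:main} shows that the degree of $E$ governs this. It also shows that homomorphisms can miss the truth by a factor of two. Below, $\fsp_m$ consists of $m\times m$ matrices, with $m$ even.

\begin{theorem}\label{thm:symplectic}
Let $E/\Q_p$ have degree $d$. Let $m_0$ be the least $m$ for which $\cB(\fsl_3(E))$ embeds coarsely in $\cB(\fsp_m(\Q_p))$. Let $m_1$ be the least $m$ for which there is an $AN$-map from $\fsl_3(E)$ to $\fsp_m(\Q_p)$. Then
\[
d+2\le m_0\le d+4\sqrt d+5,\qquad 2d+2\le m_1\le 2d+4\sqrt d+4 .
\]
\end{theorem}

We make no claim about symmetric spaces. Our construction of embeddings uses total disconnectedness in an essential way.

\subsection{Main ideas}

The building $\cB(\fg)$ is quasi-isometric to the solvable group $P=N\rtimes A$. Since $P$ is amenable, a coarse embedding can be replaced by a random one whose law is invariant under $P$. The multiplicative ergodic theorem then describes the image of each coset $gA$ by a grading of $\fh$. If $u$ lies in the root group of $\alpha$, the cosets $gA$ and $guA$ stay close along a half-space. Their gradings therefore differ by a unipotent element whose weights lie on the ray through $\alpha$.

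These elements give a map $T$ from $N$ to the target group. The commutator relations in $N$ force the increment of $T$ along one root group to be constant along every other root group. So $T$ behaves like a homomorphism, with one exception: nothing controls it \emph{inside} the root group of a simple root. A counting argument shows that $T$ is nondegenerate. Otherwise, exponentially many points would be mapped into a ball that is too small for them. This proves that a weak $AN$-map exists.

The exception looks like a defect of the argument, but it is the right answer. Given a weak $AN$-map, the image of a simple root group $U$ generates a larger unipotent group $L$ that maps onto $U$. There may be no homomorphic section $U\to L$. For the geometry, we only need a section that respects the nested compact open subgroups of $U$ and $L$. Over $\Q_p$, such a section always exists: expand an element of $U$ in digits, and lift each digit separately. This gives the converse, and the examples come from writing down suitable matrices.

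\subsection{Related Work}

Quasi-isometries and coarse equivalences of higher rank spaces are understood through the work of Kleiner--Leeb~\cite{KL}, Eskin--Farb~\cite{EF} and Kramer--Weiss~\cite{KW}. The closest work to ours is Fisher--Whyte~\cite{FW}, from which we take the notion of an $AN$-map. The lower bound on distances in \S\ref{sec:construct} follows their argument that $AN$-maps are undistorted. Nguyen~\cite{Ngu} treated reducible spaces of equal rank, and Bader--Bensaid--Petyt~\cite{BBP} recently revisited embeddings between spaces of the same rank and spherical type.

Embeddings that are far from $AN$-maps were found in~\cite{FW,Ngu}, and Bensaid--Nguyen~\cite{BN} embedded products of trees in all thick cocompact Euclidean buildings of the same rank. The domains in those constructions are products of rank one spaces. In Theorem~\ref{thm:unitary}, the domain is irreducible and no $AN$-map exists at all. Bensaid~\cite{Ben} answered his question on Euclidean factors when the rank of the domain exceeds that of the target by at least two.

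Several of our tools are borrowed. Passing from a coarse embedding to a cocycle goes back to Gromov, and was developed for amenable groups by Shalom~\cite{Sha}. The multiplicative ergodic theorem was used in Margulis's proof of superrigidity~\cite{Mar}. Arguments that play commutation relations against rays of Lyapunov weights are familiar from higher rank abelian actions, as in Einsiedler--Katok~\cite{EK} and Damjanovi\'c--Katok~\cite{DK}. The $\sqrt d\times\sqrt d$ arrangement in \S\ref{sec:symplectic} is the one used by Cagliero--Rojas~\cite{CR} for small representations of Heisenberg algebras.

\section{Proof of (ii)$\Rightarrow$(iii) in Theorem~\ref{thm:main}}\label{sec:nec}

We start with the groups and their metrics. Logarithms of norms are to base $p$. Give $\fg$ and $\fh$ the sup norms of some bases. For an automorphism $g$ of either algebra, put
\[
|g|=\log\max(\|g\|,\|g^{-1}\|)\in\Z_{\ge0},\qquad d(g,g')=|g^{-1}g'|.
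\]
Let $H=\Aut(\fh)$ and $N=\exp(\ad\fn)$. We usually write $\exp X$ for $\exp(\ad X)$. Let $A\cong\Z^\Delta$ be the group of automorphisms $a$ of $\fg$ that act on each $\fg_\alpha$ as $p^{\alpha(a)}$, where $\alpha\mapsto\alpha(a)\in\Z$ is additive, and act trivially on $\fg_0$. Put $P=N\rtimes A$. By the Cartan and Iwasawa decompositions~\cite{Tits}, $H$ is quasi-isometric to $\cB(\fh)$, and $P$ is quasi-isometric to $\cB(\fg)$.

The elements of length zero form compact open subgroups $P_0\le P$ and $H_0\le H$. Let $m=\dim\fh$. A coset $hH_0$ is determined by the lattice $h\Z_p^m$. Counting lattices between $p^R\Z_p^m$ and $p^{-R}\Z_p^m$ shows that
\begin{equation}\label{eq:growth}
\text{a ball of radius $R$ in $H$ contains at most $p^{2m^2R}$ cosets of $H_0$.}
\end{equation}

For $\alpha\in\Phi^+$, let $U_\alpha$ be the exponential of the sum of the root spaces of the positive roots proportional to $\alpha$. Call $\alpha$ \emph{basic} if it is proportional to a simple root. The root spaces of the non-basic positive roots span an ideal $\fn'$ of $\fn$. Put $N'=\exp\fn'$. A \emph{top root} is the highest root of a simple factor of $\fg$. The following standard facts are proved in the appendix.

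\begin{fact}\label{fact:roots}
Let $\gamma\in\Phi^+$.
\begin{enumerate}
\item[(a)] If $\gamma$ is not basic, then $\fg_\gamma=[\fg_\alpha,\fg_{\gamma-\alpha}]$ for some $\alpha\in\Delta$ with $\gamma-\alpha\in\Phi^+$. Hence the groups $U_\alpha$, $\alpha\in\Delta$, generate $N$.
\item[(b)] If $\gamma$ is not a top root and $0\ne X\in\fg_\gamma$, then $[X,\fg_\alpha]\ne0$ for some $\alpha\in\Delta$ that is not proportional to $\gamma$.
\end{enumerate}
\end{fact}

\subsection{Random embeddings and their gradings}

Assume (ii). A coarse embedding of a geodesic space is coarsely Lipschitz. Taking its component in $\cB(\fh)$, we obtain a map $\phi:P\to H$ that is constant on cosets $gP_0$ and has $\phi(1)=1$. For some constant $K$, it satisfies the following conditions.
\begin{enumerate}
\item[(E1)] $d(\phi(g),\phi(g'))\le K\,d(g,g')$ for all $g,g'\in P$.
\item[(E2)] In any ball of radius $R\ge1$ in $P$, at most $KR^k$ cosets of $P_0$ are mapped into a given coset of $H_0$.
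\end{enumerate}
For (E2), note that the image of such a ball in $\R^k$ is covered by $O(R^k)$ unit balls, and that sets of bounded diameter have preimages of bounded diameter.

Let $\Omega$ be the set of all such maps, for this $K$. It is compact and metrizable in the topology of pointwise convergence. The group $P$ acts on it continuously, on the right, by
\[
(\phi g)(g')=\phi(g)^{-1}\phi(gg').
\]
As $P$ is solvable, there is an ergodic $P$-invariant probability measure $\mu$ on $\Omega$. By Lusin's theorem, $g\mapsto F(\phi g)$ is continuous in measure for every measurable $F$ with values in a finite-dimensional vector space.

In this section, identities involving $\phi$ hold almost everywhere for each fixed choice of the other variables. We will only need countably many of them at once.

\begin{theorem}[Oseledets, Raghunathan; see~\cite{Rag} and Chapter V of~\cite{Mar}]\label{thm:met}
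Take an invertible measure-preserving transformation of a probability space, and a measurable map from the space to a compact subset of $\mathrm{GL}_m(\Q_p)$. Let $(c_j)_{j\in\Z}$ be the cocycle that they generate. At almost every point there is a splitting $\Q_p^m=\bigoplus_{t\in\R}V_t$, measurable and equivariant, such that $\frac1j\log\|c_jv\|\to t$ as $j\to\pm\infty$ for every nonzero $v\in V_t$.
\end{theorem}

We identify $\R\Phi$ with $\mathrm{Hom}(A,\R)$. Applying Theorem~\ref{thm:met} to the commuting elements of $A$ gives the next lemma, whose routine proof is in the appendix.

\begin{lemma}\label{lem:grading}
For almost every $\phi$ there is a Lie algebra grading $\fh=\bigoplus_{\lambda\in\R\Phi}\fh_\lambda(\phi)$, depending measurably on $\phi$, such that for all $a\in A$ we have $\fh_\lambda(\phi a)=\phi(a)^{-1}\fh_\lambda(\phi)$ and
\[
\lim_{j\to+\infty}\tfrac1j\log\|\phi(a^j)^{-1}Y\|=\max\{\lambda(a):Y_\lambda\ne0\}\qquad(0\ne Y\in\fh).
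\]
Here $Y_\lambda$ is the component of $Y$ in $\fh_\lambda(\phi)$.
\end{lemma}

For $g\in N$, put $\fh^g_\lambda=\phi(g)\fh_\lambda(\phi g)$, and abbreviate $\fh_\lambda=\fh^1_\lambda$. The grading $(\fh^g_\lambda)$ describes the growth of $\|\phi(ga^j)^{-1}Y\|$ in the same way. Suppose that $u\in N$ and that $a^{-j}ua^j$ stays bounded as $j\to+\infty$. By (E1), the points $\phi(ga^j)$ and $\phi(gua^j)$ stay at bounded distance. Hence
\begin{equation}\label{eq:filtration}
\bigoplus_{\lambda(a)\le t}\fh^g_\lambda=\bigoplus_{\lambda(a)\le t}\fh^{gu}_\lambda\qquad(t\in\R).
\end{equation}

Let $C$ be the closed cone spanned by $\Delta$. Equation~\eqref{eq:filtration} applies to all $u\in N$ if $\alpha(a)\le0$ for all $\alpha\in\Delta$. Intersecting over these $a$, we see that
\[
F_\lambda=\bigoplus_{\nu\in\lambda+C}\fh^g_\nu\qquad\text{and}\qquad F^+_\lambda=\sum_{\nu\in\lambda+C,\ \nu\ne\lambda}F_\nu
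\]
do not depend on $g$. Every $\fh^g_\lambda$ is a complement of $F^+_\lambda$ in $F_\lambda$. In particular, the set of weights that occur is $P$-invariant, and so it is almost surely a fixed finite set.

\begin{definition}
For $g\in N$, let $T(g)=T_\phi(g)$ be the linear map of $\fh$ that sends each $\fh_\lambda$ onto $\fh^g_\lambda$ and induces the identity on each $F_\lambda/F^+_\lambda$.
\end{definition}

Both gradings identify $\fh$ with the graded Lie algebra $\bigoplus F_\lambda/F_\lambda^+$. So $T(g)$ is a unipotent automorphism of $\fh$. As derivations of $\fh$ are inner, $T(g)\in\exp\mathfrak u$, where $\mathfrak u=\bigoplus_{\lambda\in C\setminus\{0\}}\fh_\lambda$. If $\Pi^g_\lambda$ denotes the projection to $\fh_\lambda^g$, then $T(g)=\sum_\lambda\Pi^g_\lambda\Pi^1_\lambda$. Thus $T(g)$ is continuous in measure as a function of $g$. The definitions also give, for $a\in A$ and $g,u\in N$,
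\begin{align}
T_{\phi a}(u)&=\phi(a)^{-1}\,T_\phi(aua^{-1})\,\phi(a),\label{eq:Aeq}\\
T_{\phi g}(u)&=\phi(g)^{-1}\,T_\phi(gu)\,T_\phi(g)^{-1}\phi(g).\label{eq:Neq}
\end{align}

\subsection{Multiplicativity through extreme rays}

Define the increment $D(g,u)=T(g)^{-1}T(gu)$. Weights of endomorphisms of $\fh$ refer to the grading $(\fh_\lambda)$.

\begin{claim}\label{clm:ray}
If $u\in U_\alpha$, then $D(g,u)\in\exp\bigoplus_{s>0}\fh_{s\alpha}$.
\end{claim}

\begin{proof}
Equation~\eqref{eq:filtration} holds for every $a$ with $\alpha(a)\le0$. A functional that is nonpositive on all these $a$ is a nonnegative multiple of $\alpha$. Hence $\fh^{gu}_\lambda\subseteq\bigoplus_{s\ge0}\fh^g_{\lambda+s\alpha}$. It follows that $D(g,u)-1$ maps $\fh_\lambda$ into $\bigoplus_{s>0}\fh_{\lambda+s\alpha}$. The same is then true of the inner derivation $\log D(g,u)$.
\end{proof}

\begin{claim}\label{clm:indep}
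If $\alpha,\beta\in\Phi^+$ are not proportional, $u\in U_\alpha$ and $v\in U_\beta$, then $D(gv,u)=D(g,u)$.
\end{claim}

\begin{proof}
Write $uv=vuw$. The element $w$ is a product of elements of groups $U_\gamma$, with $\gamma$ in the open cone between $\alpha$ and $\beta$. Computing $D(g,uv)$ in two ways gives
\[
D(g,u)\,D(gu,v)=D(g,v)\,D(gv,u)\,D(gvu,w).
\]
By Claim~\ref{clm:ray}, all factors lie in the algebra of endomorphisms whose weights are in the closed cone spanned by $\alpha$ and $\beta$. The ray $\R_{\ge0}\alpha$ is a face of this cone. So discarding all components off that ray is a homomorphism of algebras. It fixes $D(g,u)$ and $D(gv,u)$, and it sends the other three factors to $1$.
\end{proof}

We record what this says about $T$. If $\gamma$ is not basic, then $N$ is generated by root groups of roots not proportional to $\gamma$, by Fact~\ref{fact:roots}(a). So $D(g,u)=T(u)$ for all $g\in N$ and $u\in U_\gamma$. Therefore
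\begin{equation}\label{eq:hom}
T(gn)=T(g)T(n)\qquad(g\in N,\ n\in N').
\end{equation}
Now let $\alpha,\beta$ be distinct simple roots, $u\in U_\alpha$, $v\in U_\beta$ and $n\in N'$. Claim~\ref{clm:indep} gives $T(nu)=T(n)T(u)$ and $T(vu)=T(v)T(u)$. Together with \eqref{eq:hom}, this yields
\begin{equation}\label{eq:comm}
T(u)T(n)T(u)^{-1}=T(unu^{-1}),\qquad T(u)T(v)=T(v)T(u)\,T(u^{-1}v^{-1}uv),
\end{equation}
where $u^{-1}v^{-1}uv\in N'$.

\begin{claim}\label{clm:linear}
There is a measurable family of $\Q_p$-linear Lie algebra homomorphisms $\psi_\phi:\fn'\to\fh$ such that $T_\phi(\exp X)=\exp\psi_\phi(X)$ for each $X\in\fn'$.
\end{claim}

\begin{proof}
The measurable maps $\phi\mapsto Y(\phi)\in\mathfrak u$, modulo null sets, form a nilpotent Lie algebra. By \eqref{eq:hom}, $T$ is a homomorphism from $N'$ to the corresponding group. Under the Mal'cev correspondence between nilpotent $\Q$-Lie algebras and uniquely divisible nilpotent groups, it induces a homomorphism of $\Q$-Lie algebras. This map is continuous in measure, so it is $\Q_p$-linear. Define $\psi_\phi$ by its values on a basis.
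\end{proof}

Choose a basis of each basic root space. Extend $\psi_\phi$ linearly to $\fn$ by requiring $T_\phi(\exp X)=\exp\psi_\phi(X)$ for the basis vectors $X$. By Claim~\ref{clm:ray}, $\psi_\phi(\fg_\alpha)\subseteq\bigoplus_{s>0}\fh_{s\alpha}$ for all $\alpha\in\Phi^+$.

\begin{claim}\label{clm:brackets}
For any such choice of bases, and almost every $\phi$, the map $\psi=\psi_\phi$ satisfies \eqref{eq:bracket} for all non-proportional $\alpha,\beta\in\Phi^+$.
\end{claim}

\begin{proof}
Write $\hat X=(X,\psi X)\in\fn\oplus\mathfrak u$, and let $\fm=\{\hat Y:Y\in\fn'\}$. This is a subalgebra, by Claim~\ref{clm:linear}. Let $X$ be a basic basis vector. The first identity in \eqref{eq:comm} shows that $\exp(\ad\hat X)$ preserves $\fm$. So its logarithm $\ad\hat X$ does too, which is \eqref{eq:bracket} for $X$ and any $Y\in\fn'$.

Next let $X,Y$ be basic basis vectors whose roots are not proportional. By the second identity in \eqref{eq:comm}, $\exp\hat X$ and $\exp\hat Y$ commute modulo $\exp\fm$. Two elements of a nilpotent Lie algebra in characteristic zero commute if their exponentials do. Applying this in the normalizer of $\fm$, taken modulo $\fm$, we get $[\hat X,\hat Y]\in\fm$. This is \eqref{eq:bracket} for $X$ and $Y$. Bilinearity finishes the proof.
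\end{proof}

\subsection{Nondegeneracy through counting}

The next lemma is the only place where (E2) is used.

\begin{lemma}\label{lem:count}
Let $\theta\in\Phi^+$ and $0\ne X\in\fg_\theta$. It is impossible that $T_\phi(\exp tX)=1$ almost surely for every $t\in\Q_p$.
\end{lemma}

\begin{proof}
Suppose that this holds. Rescale $X$ so that $u_t=\exp tX$ lies in $P_0$ exactly when $t\in\Z_p$. For such $t$ we have $\phi(u_t)=1$, so $\phi$ and $\phi u_t$ have the same grading. Write $\Pi_\lambda(\phi)$ for the projection to $\fh_\lambda(\phi)$.

Fix $a\in A$ with $\theta(a)\ge1$, and put $\eps=1/(8m^2)$. Call $\phi$ \emph{$j$-good} if, for every weight $\lambda$,
\[
\|\phi(a^j)^{-1}\Pi_\lambda(\phi)\|\le p^{j(\lambda(a)+\eps)}\qquad\text{and}\qquad\|\Pi_\lambda(\phi)\,\phi(a^j)\|\le p^{j(-\lambda(a)+\eps)}.
\]
By Lemma~\ref{lem:grading}, the first bound holds with probability tending to $1$. We have
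\[
\Pi_\lambda(\phi)\,\phi(a^j)=\big((\phi a^j)(a^{-j})\big)^{-1}\Pi_\lambda(\phi a^j).
\]
So the second bound is the first one for $a^{-1}$ at the point $\phi a^j$, and it also holds with probability tending to $1$. By invariance of $\mu$ and Markov's inequality, for large $j$ there is a $j$-good $\phi$ such that $\phi u_t$ is $j$-good, with the same grading, for at least half of the integers $0\le t<p^j$.

For each such $t$, we have $\phi(u_ta^j)=(\phi u_t)(a^j)$, and
\[
\phi(a^j)^{-1}\phi(u_ta^j)=\sum_\lambda\phi(a^j)^{-1}\Pi_\lambda(\phi)\cdot\Pi_\lambda(\phi u_t)\,(\phi u_t)(a^j)
\]
has norm at most $p^{2\eps j}$. The same bound holds for its inverse. Thus all these points $\phi(u_ta^j)$ lie in a ball of radius $2\eps j$.

The points $u_ta^j$, $0\le t<p^j$, lie within distance $j|a|$ of the identity. They lie in distinct cosets of $P_0$, because
\[
(u_ta^j)^{-1}u_{t'}a^j=\exp\big(p^{-j\theta(a)}(t'-t)X\big).
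\]
By \eqref{eq:growth} and (E2), we get $p^j/2\le p^{j/2}K(j|a|)^k$. This is false for large $j$.
\end{proof}

\begin{claim}\label{clm:top}
Let $\theta$ be the top root of a factor of rank at least two. Almost surely, $\psi_\phi$ is injective on $\fg_\theta$ and maps it into $\fh_\theta(\phi)$.
\end{claim}

\begin{proof}
The root $\theta$ is not basic. For $X\in\fg_\theta$, $a\in A$ and $g\in N$, equations \eqref{eq:Aeq}, \eqref{eq:Neq} and \eqref{eq:hom} give
\[
\psi_{\phi a}(X)=p^{\theta(a)}\phi(a)^{-1}\psi_\phi(X),\qquad\psi_{\phi g}(X)=\phi(g)^{-1}T_\phi(g)\psi_\phi(X).
\]
So the kernel of $\psi_\phi$ on $\fg_\theta$ is $P$-invariant, and hence almost surely constant. It is zero by Lemma~\ref{lem:count}.

Let $Z(\phi)$ be the component of $\psi_\phi(X)$ of some weight $\lambda\ne\theta$. Choose $a$ with $\lambda(a)>\theta(a)$. If $Z(\phi)\ne0$, then
\[
\|Z(\phi a^j)\|=p^{-j\theta(a)}\|\phi(a^j)^{-1}Z(\phi)\|\longrightarrow\infty .
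\]
By Poincar\'e recurrence, this happens only on a null set.
\end{proof}

\begin{claim}\label{clm:tree}
Let $X$ span the root space $\fg_\alpha$ of a rank one factor. Almost surely, $T_\phi(\exp tX)\ne1$ for some $t\in\Q$.
\end{claim}

\begin{proof}
Let $B$ be the set on which the claim fails. By continuity in measure, for each $u\in U_\alpha$ we have $T_\phi(u)=1$ almost everywhere on $B$. So $B$ is invariant, up to null sets, under $A$ by \eqref{eq:Aeq}, and under $U_\alpha$ by \eqref{eq:Neq}. It is invariant under the other root groups by \eqref{eq:Neq} and Claim~\ref{clm:indep}. Thus $\mu(B)\in\{0,1\}$, and Lemma~\ref{lem:count} excludes the value $1$.
\end{proof}

\begin{proof}[Proof of (ii)$\Rightarrow$(iii)]
Fix $\phi$ for which Claims~\ref{clm:top} and~\ref{clm:tree} hold. We also require Claim~\ref{clm:brackets} to hold for all the countably many choices of bases obtained by rescaling, by rationals, the basis vectors in the rank one factors. Choose these vectors so that $\psi=\psi_\phi$ is nonzero on each of them.

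We define $s_\alpha>0$ for $\alpha\in\Phi^+$. In a factor of rank at least two, let $s_\alpha=1$. In a rank one factor, choose $s_\alpha$ so that $\psi(\fg_\alpha)$ has a nonzero component of weight $s_\alpha\alpha$. For $X\in\fg_\alpha$, let $\psi_0X$ be the component of $\psi X$ of weight $s_\alpha\alpha$.

Let $\alpha,\beta$ be non-proportional. The weights $s\alpha+s'\beta$ are distinct for distinct pairs $(s,s')$. Taking the component of weight $s_\alpha\alpha+s_\beta\beta$ in \eqref{eq:bracket} therefore shows that $\psi_0$ satisfies \eqref{eq:bracket} as well. (If $\alpha$ and $\beta$ belong to different factors, the right side is zero.)

The map $\psi_0$ is injective on the top root spaces. By Fact~\ref{fact:roots}(b) and \eqref{eq:bracket}, a nonzero vector in its kernel in any other root space would produce one of greater height. So $\psi_0$ is injective on every root space, and hence on $\fn$.

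Finally, the vectors $s_\alpha\alpha$, $\alpha\in\Delta$, are linearly independent. Choose a $\Q$-linear map $\R\Phi\to\Q\Phi$ that sends each $s_\alpha\alpha$ to $\alpha$, and push the grading forward along it. With this grading, $\psi_0$ is a weak $AN$-map.
\end{proof}

\section{Embeddings through weak $AN$-maps}\label{sec:construct}

The implication (i)$\Rightarrow$(ii) is trivial, so the following lemma completes the proof of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:construct}
A weak $AN$-map from $\fg$ to $\fh$ gives a quasi-isometric embedding $P\to H$.
\end{lemma}

We need two tools. The first describes the algebra generated by the image of a weak $AN$-map $\psi$.

\begin{claim}\label{clm:cover}
There is a graded subalgebra $\fl=\fl'\oplus\bigoplus_{\alpha\in\Delta}\fl_\alpha$ of $\fh$ and a graded surjective homomorphism $\pi:\fl\to\fn$ with the following properties.
\begin{itemize}
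\item $\fl'$ is an ideal of $\fl$, and $\pi$ maps it isomorphically onto $\fn'$.
\item $\fl_\alpha$ is a subalgebra whose weights are positive integer multiples of $\alpha$.
\item $[\fl_\alpha,\fl_\beta]\subseteq\fl'$ for distinct $\alpha,\beta\in\Delta$.
\end{itemize}
\end{claim}

\begin{proof}
We first check that \eqref{eq:bracket} also holds for proportional non-basic roots $\gamma,\gamma'$. Let $Y\in\fg_{\gamma'}$. By Fact~\ref{fact:roots}(a), it suffices to treat $X=[X_1,X_2]$ with $X_1\in\fg_\alpha$ and $X_2\in\fg_{\gamma-\alpha}$. The Jacobi identity gives
\[
[\psi X,\psi Y]=[\psi X_1,[\psi X_2,\psi Y]]-[\psi X_2,[\psi X_1,\psi Y]].
\]
Every bracket on the right is between non-proportional weights. So the right side equals $\psi[X,Y]$.

Let $\fl$ be the subalgebra of $\fn\oplus\fh$ generated by the graph of $\psi$, and let $\pi$ be the projection to $\fn$. Let $\fl'$ be the graph over $\fn'$. By the previous paragraph and \eqref{eq:bracket}, it is an ideal. Let $\fl_\alpha$ be generated by the graph over $\fg_\alpha\oplus\fg_{2\alpha}$. For distinct $\alpha,\beta\in\Delta$, the generators of $\fl_\alpha$ and $\fl_\beta$ commute modulo $\fl'$. So $\fl$ is the sum of $\fl'$ and the $\fl_\alpha$. The sum is direct because the weights are different.

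It remains to show that the projection $\fl\to\fh$ is injective. Its kernel is a graded ideal of $\fn\oplus0$. If it is nonzero, Fact~\ref{fact:roots}(b) shows that it meets $\fg_\theta\oplus 0$ nontrivially for some top root $\theta$. But the part of $\fl$ of weight $\theta$ is the graph of $\psi$ on $\fg_\theta$, since either $\theta$ is non-basic or its factor is $\fsl_2(\Q_p)$. This contradicts the injectivity of $\psi$.
\end{proof}

For $\alpha\in\Delta$, put $L_\alpha=\exp\fl_\alpha$. Then $\pi$ induces a surjection $L_\alpha\to U_\alpha$. Let $\delta$ be the automorphism of both groups that multiplies vectors of weight $i\alpha$ by $p^i$. It is contracting, and it commutes with $\pi$. So there is a compact open subgroup $L_\alpha(0)$ that $\delta$ maps into itself: intersect the preimages of any compact open subgroup under $\delta^i$, $i\ge0$. For $j\in\Z$, put $L_\alpha(j)=\delta^jL_\alpha(0)$ and $U_\alpha(j)=\pi L_\alpha(j)$. These are decreasing chains of compact open subgroups, which exhaust the groups and shrink to the identity.

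The second tool replaces the missing homomorphism.

\begin{claim}\label{clm:section}
There is a map $\sigma_\alpha:U_\alpha\to L_\alpha$ with $\pi\sigma_\alpha=\mathrm{id}$ such that, for all $j\in\Z$,
\[
u^{-1}v\in U_\alpha(j)\quad\Longrightarrow\quad\sigma_\alpha(u)^{-1}\sigma_\alpha(v)\in L_\alpha(j).
\]
\end{claim}

\begin{proof}
Choose a set of \emph{digits}, meaning representatives of $U_\alpha(0)/U_\alpha(1)$, that includes $1$. Lift each digit $r$ to $\tilde r\in L_\alpha(0)$, with $\tilde1=1$. Every $u\in U_\alpha$ has a unique convergent expansion
\[
u=\cdots\delta^{-1}(r_{-1})\,r_0\,\delta(r_1)\,\delta^2(r_2)\cdots
\]
in which $r_i=1$ for all sufficiently negative $i$. Let $\sigma_\alpha(u)$ be the same product with each $r_i$ replaced by $\tilde r_i$. It converges, and it projects to $u$. If $u^{-1}v\in U_\alpha(j)$, then $u$ and $v$ have the same digits in all positions $i<j$. These factors cancel in $\sigma_\alpha(u)^{-1}\sigma_\alpha(v)$, and the remaining ones lie in $L_\alpha(j)$.
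\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:construct}]
Replace $A$ by a subgroup of finite index on which all weights of $\fh$ are integral. Let $\rho(a)\in H$ act on $\fh_\lambda$ as $p^{\lambda(a)}$. Put $L=\exp\fl\le H$ and $L'=\exp\fl'$. By Claim~\ref{clm:cover},
\[
N/N'=\prod_{\alpha\in\Delta}U_\alpha,\qquad L/L'=\prod_{\alpha\in\Delta}L_\alpha,
\]
and $L$ is the fibre product of $N$ and $L/L'$ over $N/N'$, as a topological group. Write $n_\alpha$ and $l_\alpha$ for the components of $n\in N$ and $l\in L$ in these quotients. Let $\sigma(n)$ be the unique element of $L$ with $\pi\sigma(n)=n$ and $\sigma(n)_\alpha=\sigma_\alpha(n_\alpha)$ for all $\alpha\in\Delta$. Our embedding is
\[
f(na)=\sigma(n)\rho(a).
\]
For $g=na$ and $g'=n'a'$, put
\[
b=a^{-1}a',\qquad w=a^{-1}n^{-1}n'a,\qquad l=\rho(a)^{-1}\sigma(n)^{-1}\sigma(n')\rho(a).
\]
Then $g^{-1}g'=wb$, $f(g)^{-1}f(g')=l\rho(b)$, and $\pi(l)=w$.

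\medskip\noindent{\bf Upper bound:} Suppose that $d(g,g')$ is bounded. Then $b$ and $w$ lie in compact sets. So there is an $R$, depending only on the bound, with $w_\alpha\in U_\alpha(-R)$ for all $\alpha\in\Delta$. Conjugation by $a$ acts on $U_\alpha$ as $\delta^{\alpha(a)}$, and so does conjugation by $\rho(a)$ on $L_\alpha$. Hence $n_\alpha^{-1}n'_\alpha\in U_\alpha(\alpha(a)-R)$. By Claim~\ref{clm:section}, $l_\alpha\in L_\alpha(-R)$. Since $\pi(l)=w$ is also bounded, $l$ lies in a compact set. Thus $f$ sends pairs at bounded distance to pairs at bounded distance. As $P$ is quasi-isometric to a geodesic space, $f$ is coarsely Lipschitz.

\medskip\noindent{\bf Lower bound:} Put $h=l\rho(b)$. The map $l-1$ strictly raises weights, so $h$ has the same eigenvalues as $\rho(b)$. These include $p^{\alpha(b)}$ for all $\alpha\in\Delta$. Therefore $|h|\ge\max_{\alpha\in\Delta}|\alpha(b)|$, which implies that $|b|$ and $|\rho(b)|$ are $O(|h|)$. Hence $|l|=O(|h|)$.

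Write $l=\exp Y$ with $Y\in\fl$. The operator $\ad Y$ is a fixed polynomial in $l$, and $w=\exp(\pi Y)$ and its inverse are fixed polynomials in $Y$. So $|w|=O(|l|+1)$. Altogether,
\[
d(g,g')\le|w|+|b|=O\big(d(f(g),f(g'))+1\big).\qedhere
\]
\end{proof}

\section{A weak $AN$-map for unitary groups}\label{sec:unitary}

In both of our examples, $\fg=\fsl_3(E)$. Its positive roots are $\alpha$, $\beta$ and $\alpha+\beta$, and each root space is an abelian copy of $E$. So a weak $AN$-map is a grading of $\fh$ together with injective $\Q_p$-linear maps $x,y,z:E\to\fh$, of weights $\alpha$, $\beta$ and $\alpha+\beta$, such that
\begin{equation}\label{eq:heis}
[x(a),y(b)]=z(ab),\qquad[x(a),z(c)]=[y(b),z(c)]=0\qquad(a,b,c\in E).
\end{equation}
For an $AN$-map, the three images must also be abelian.

Let $E/\Q_p$ be quadratic, with conjugation $a\mapsto\bar a$. The algebra $\fsu_5$ consists of the traceless $5\times5$ matrices over $E$ with $X_{ij}=-\overline{X_{6-j,6-i}}$. The matrices $\mathrm{diag}(e_1,e_2,0,-e_2,-e_1)$, with $e_1,e_2\in\Q_p$, form the Lie algebra of a maximal split torus. The roots $\pm e_i$ and $\pm e_1\pm e_2$ have multiplicity two, and the roots $\pm2e_i$ have multiplicity one.

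\begin{construction}\label{con:unitary}
Grade $\fsu_5$ by setting $e_1=\alpha$ and $e_2=\beta$. With $\mathsf E_{ij}$ the matrix units, put
\[
x(a)=a\mathsf E_{13}-\bar a\mathsf E_{35},\qquad y(b)=\bar b\mathsf E_{23}-b\mathsf E_{34},\qquad z(c)=-c\mathsf E_{14}+\bar c\mathsf E_{25}.
\]
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:unitary}]
We have $x(a)y(b)=-ab\,\mathsf E_{14}$ and $y(b)x(a)=-\overline{ab}\,\mathsf E_{25}$. The products of $z(c)$ with $x(a)$ or $y(b)$ vanish in both orders. So \eqref{eq:heis} holds, and Lemma~\ref{lem:construct} gives the embedding. Note that
\[
[x(a),x(a')]=(a'\bar a-a\bar a')\,\mathsf E_{15}.
\]
Thus the root space of $e_1$ is not abelian. By symmetry under the Weyl group, none of the root spaces of $\pm e_1,\pm e_2$ is abelian.

Suppose that there were an $AN$-map. Its grading involves two independent weights, so it comes from a split torus of rank two in the adjoint group. This torus is maximal, and all maximal split tori are conjugate. Hence $\fh_\alpha$, $\fh_\beta$ and $\fh_{\alpha+\beta}$ are root spaces of $\fsu_5$. Each contains a copy of $E$, so each has dimension exactly two and equals that copy. In particular all three are abelian. The three roots must then be of the form $\pm e_1\pm e_2$. But no root of this form is the sum of two others of this form.
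\end{proof}

\section{A weak $AN$-map for symplectic groups}\label{sec:symplectic}

Now let $E/\Q_p$ have degree $d$. For a symplectic space $(V,\omega)$, we identify $\fsp(V)$ with $\mathrm{Sym}^2V$. The product $uv$ acts by $w\mapsto\omega(u,w)v+\omega(v,w)u$, and
\[
[uv,u'v']=\omega(u,u')\,vv'+\omega(v,u')\,uv'+\omega(u,v')\,vu'+\omega(v,v')\,uu'.
\]

\begin{construction}\label{con:symplectic}
Write $E=\Q_p(\xi)$ and $k=\lceil\sqrt d\,\rceil$. Let $V_0$ be a symplectic space of dimension at least $d$. Choose linear maps $\iota,\iota':E\to V_0$ with $\omega(\iota a,\iota'b)=\tr_{E/\Q_p}(ab)$. Let $V$ be the orthogonal sum of $V_0$ and $2k$ hyperbolic planes. Pick one nonzero vector in each plane, and call these $e_0,\dots,e_{k-1},f_0,\dots,f_{k-1}$. Give weight $\alpha$ to the $e_i$, weight $\beta$ to the $f_j$, the opposite weights to their dual vectors, and weight $0$ to $V_0$. Put
\[
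x(a)=\sum_ie_i\,\iota(\xi^ia),\qquad y(b)=\sum_jf_j\,\iota'(\xi^{kj}b),\qquad z(c)=\sum_{i,j}\tr(\xi^{i+kj}c)\,e_if_j .
\]
\end{construction}

\begin{claim}\label{clm:symp}
Construction~\ref{con:symplectic} is a weak $AN$-map. It is an $AN$-map if $\iota$ and $\iota'$ have isotropic images.
\end{claim}

\begin{proof}
The vectors $e_i,f_j$ are orthogonal to each other and to $V_0$. So the bracket formula gives \eqref{eq:heis}, and shows that $z(E)$ is abelian. If the two images are isotropic, it also shows that $x(E)$ and $y(E)$ are abelian. The powers $\xi^{i+kj}$ span $E$, so $z$ is injective. By \eqref{eq:heis}, $x$ and $y$ are injective too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:symplectic}]
The upper bounds follow from Claim~\ref{clm:symp} and Lemma~\ref{lem:construct}. For $m_0$, take $\dim V_0=2\lceil d/2\rceil$. For $m_1$, take $\dim V_0=2d$ and let the two images be complementary Lagrangians.

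For the lower bounds, we use a simple observation. If $\ell$ is a nonzero linear functional on $E$, then the form $(a,b)\mapsto\ell(ab)$ has rank $d$.

\medskip\noindent{\bf Coarse embeddings:} By Theorem~\ref{thm:main}, a coarse embedding gives a weak $AN$-map to $\fsp(V)$. Its grading comes from a split torus, so it is induced by a grading of $V$. Choose $v\in V_\lambda$ and a linear functional $w$ on $V$ such that $\ell(c)=w(z(c)v)$ is not identically zero. Then
\[
\ell(ab)=w(x(a)y(b)v)-w(y(b)x(a)v).
\]
The two forms on the right factor through $V_{\lambda+\beta}$ and $V_{\lambda+\alpha}$. So these two spaces have total dimension at least $d$. The spaces $V_\lambda$ and $V_{\lambda+\alpha+\beta}$ are nonzero as well. Thus $\dim V\ge d+2$.

\medskip\noindent{\bf $AN$-maps:} The form $\omega(z(1)v,v')$ is symmetric and nonzero. Choose $v$ with $\omega(z(1)v,v)\ne0$. For $X,Y\in\fsp(V)$, we have
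\[
\omega([X,Y]v,v)=2\,\omega(Xv,Yv).
\]
The left side is a nondegenerate form on $x(E)\oplus y(E)$. Indeed, both summands are abelian, and they are paired by $\ell(ab)$ with $\ell(c)=\omega(z(c)v,v)$. Hence $W=(x(E)\oplus y(E))v$ is a nondegenerate subspace of dimension $2d$. The same identity shows that the nonzero vector $z(1)v$ is orthogonal to $W$. So $W\ne V$, and $\dim V\ge2d+2$.
\end{proof}

\appendix
\section{Deferred proofs from \S\ref{sec:nec}}

\begin{proof}[Proof of Fact~\ref{fact:roots}]
Every nonzero $X\in\fg_\alpha$ belongs to an $\fsl_2$-triple whose semisimple element is the coroot $\alpha^\vee$; see Chapter I of~\cite{Sel}. For a root $\beta$ not proportional to $\alpha$, the map $\ad X:\fg_\beta\to\fg_{\beta+\alpha}$ is therefore injective if $\langle\beta,\alpha^\vee\rangle\le-1$, and surjective if $\langle\beta,\alpha^\vee\rangle\ge-1$.

For (a), choose $\alpha\in\Delta$ with $\langle\gamma,\alpha^\vee\rangle\ge1$. Then $\gamma-\alpha$ is a positive root, and surjectivity applies to it. It follows that $\fn'\subseteq[\fn,\fn]$. So the groups $U_\alpha$, $\alpha\in\Delta$, generate the abelianization of the nilpotent group $N$, and hence generate $N$.

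For (b), the factor of $\gamma$ has rank at least two. If $\gamma$ is not dominant, choose $\alpha\in\Delta$ with $\langle\gamma,\alpha^\vee\rangle<0$. If it is dominant, then it is not basic, and we choose any $\alpha\in\Delta$ with $\gamma+\alpha\in\Phi$. This is possible since $\gamma$ is not highest. In both cases, $\gamma+\alpha$ is a root and $\alpha$ is not proportional to $\gamma$. The map $\ad X:\fg_\alpha\to\fg_{\alpha+\gamma}$ is injective or surjective, and both spaces are nonzero. So the map is nonzero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:grading}]
For $a\in A$, the maps $\phi(a^j)^{-1}$ form a cocycle over $\phi\mapsto\phi a$, with a bounded generator by (E1). Let $V^a_t(\phi)$ be the splitting from Theorem~\ref{thm:met}. Its pieces are characterized by their two-sided growth rates. For $b\in A$, we have
\[
(\phi b)(a^j)^{-1}\phi(b)^{-1}=(\phi a^j)(b)^{-1}\phi(a^j)^{-1},
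\]
and $|(\phi a^j)(b)|\le K|b|$. Hence $V^a_t(\phi b)=\phi(b)^{-1}V_t^a(\phi)$. We may thus apply Theorem~\ref{thm:met} for $b$ inside each piece of the splitting for $a$, after choosing measurable orthonormal bases of the pieces.

Do this successively for a basis $a_1,\dots,a_r$ of $A$. We obtain a measurable $A$-equivariant splitting into spaces $\fh_\lambda(\phi)$, $\lambda\in\mathrm{Hom}(A,\R)$, on which $a_i^{\pm1}$ has the single exponent $\pm\lambda(a_i)$.

Let $a=\prod a_i^{n_i}$ and $\eps>0$. Factor $\phi(a^j)^{-1}$ as a product of $r$ cocycle values, one for each $a_i^{jn_i}$, taken at translates of $\phi$. Since $\mu$ is invariant, with probability tending to $1$ the $i$th factor has norm at most $p^{j(n_i\lambda(a_i)+\eps)}$ on the space of weight $\lambda$, for every $\lambda$. So the largest exponent of $a$ on $\fh_\lambda(\phi)$ is at most $\lambda(a)$. The same bound for $a^{-1}$ shows that the smallest exponent is at least $\lambda(a)$. Therefore $V^a_t=\bigoplus_{\lambda(a)=t}\fh_\lambda$, which gives the stated limit.

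Finally, each $\phi(a^j)$ is an automorphism of $\fh$. So a vector in $[\fh_\lambda,\fh_\nu]$ has growth rate at most $(\lambda+\nu)(a)$ for every $a\in A$. Using both $a$ and $a^{-1}$, we see that all its nonzero components have weight $\lambda+\nu$.
\end{proof}

\end{document}
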